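\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{question1}{Question 1}
\newtheorem*{question2}{Question 2}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{example}[lem]{Example}
\numberwithin{equation}{section}

\def\RRR{{\mathbb R}}
\def\CCC{{\mathbb C}}
\def\AAA{{\mathcal A}}
\def\BBB{{\mathcal B}}
\def\NN{{\mathcal N}}
\def\OL{\mathrm{OL}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\title[Trace class truncated Toeplitz operators]{Trace class truncated Toeplitz
operators and operator Lipschitz functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the truncated Toeplitz operators of trace class on an arbitrary
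model space. The criterion is a packing condition on local mean square errors of
approximation of a divided difference, and it gives the trace norm up to absolute
constants. From it we obtain a necessary and sufficient condition for a function
on the real line to be operator Lipschitz. As an application, we show that if a
real operator Lipschitz function has a Lipschitz inverse, then the inverse is
operator Lipschitz.
\end{abstract}

\maketitle

\section{Introduction}

Truncated Toeplitz operators, whose systematic study goes back to
Sarason~\cite{Sa}, are the compressions of multiplication operators to the model
spaces $K_\Theta=H^2\ominus\Theta H^2$. A basic problem is to read the size of
such an operator from scalar data. Baranov, Chalendar, Fricain, Mashreghi and
Timotin~\cite{BCFMT} discovered that the classical way of doing this breaks down,
since a bounded truncated Toeplitz operator need not have a bounded symbol. They
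conjectured that bounded symbols always exist precisely when $\Theta$ is
one-component. One direction was proved by Baranov, Bessonov and
Kapustin~\cite{BBK}. The other was recently proved by Looi~\cite{Lo} and by
Ma~\cite{Ma}, who show that on all remaining model spaces even a trace class
operator may lack a bounded symbol. A theory valid for every $\Theta$ must
therefore be expressed in other terms.

We give such a description for the trace class. For Hankel operators the answer is
Peller's theorem~\cite{Pe80}, stated in terms of the Besov space $B^1_{1,1}$, and
Rochberg~\cite{Ro} found its analogue on the Paley--Wiener space. On other model
spaces there are results for special symbols or special inner
functions~\cite{LR}, and Bessonov~\cite{Be} proposed, for one-component $\Theta$,
a criterion involving oscillations with respect to a Clark measure; see also the
survey~\cite{CFT}. Theorem~\ref{th:main} below has no restriction on the symbol or
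on $\Theta$. In Clark's representation the kernel of the operator is a divided
difference $(f(x)-f(y))/(x-y)$. On each set $\{r\le|x-c|\le R\}$ we measure its
mean square distance from the divided differences of the functions
$\alpha x-\gamma/(x-\zeta)$. The trace norm is then determined by the number of
separated sets on which this distance exceeds a given level.

The constants in this theorem are absolute, which lets us treat a second and older
problem. A function $f$ on $\RRR$ is \emph{operator Lipschitz} if
$\|f(A)-f(B)\|\le C\|A-B\|$ for all bounded selfadjoint $A,B$. These are also the
functions for which the Lifshits--Krein trace formula always holds~\cite{Pe16}.
Lipschitz functions need not have this property~\cite{Fa}, although they do in
the Schatten norms with $1<p<\infty$~\cite{PS}. Necessary conditions were found
by Johnson and Williams~\cite{JW} and by Peller~\cite{Pe85}, and sufficient ones
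by Peller~\cite{Pe85} and by Arazy, Barton and Friedman~\cite{ABF}; the standard
reference is~\cite{AP}. The equivalent conditions known to us all involve
operator norms or factorizations through Hilbert space. Theorem~\ref{th:OL} gives
one that involves neither. It still contains a supremum over probability
measures, but for each measure only scalar least squares errors have to be
estimated. We use the criterion to prove an inverse function theorem for operator
Lipschitz functions, which we have not found in the literature.

Two ideas in the proofs are classical: adaptive partitions, in the manner of
Birman and Solomyak~\cite{BS}, and the expansion of the Cauchy kernel between
separated sets, as in the multipole method~\cite{GR}. Together with a piercing
theorem for unions of intervals~\cite{Al}, they give the sufficiency of the
condition. The main work is in the necessity. It rests on the fact that a divided
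difference which is close to a kernel of low rank is, on at least one of any
large number of separated sets, very close to the divided difference of a
M\"obius map.

Section~2 collects geometric lemmas, and Section~3 passes from truncated Toeplitz
operators to divided differences. The two questions and their answers are stated
in Section~4. Sufficiency is proved in Section~5 and necessity in Section~6.
Section~7 is devoted to operator Lipschitz functions.

\section{Preliminaries on kernels and annuli}

The letter $C$ denotes absolute constants; dependence on a parameter is shown by a
subscript. The sign $\asymp$ stands for a two-sided estimate with absolute
constants.

\subsection{Kernels}
Throughout, $\sigma$ is a positive Borel measure on $\RRR$, finite on bounded
sets. A \emph{kernel} on $\Omega_1\times\Omega_2$ is a function
$T\in L^2(\Omega_1\times\Omega_2,\sigma\otimes\sigma)$. We identify it with the
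integral operator from $L^2(\Omega_2,\sigma)$ to $L^2(\Omega_1,\sigma)$, and
extend it by zero when convenient. We write $s_1(T)\ge s_2(T)\ge\cdots$ for its
singular numbers, $\|T\|_1$ for its trace norm, $\|T\|_2$ for its
Hilbert--Schmidt norm, and
\[
\|T\|_\Omega=\Big(\iint_{\Omega\times\Omega}|T(x,y)|^2\,d\sigma(x)\,d\sigma(y)\Big)^{1/2}.
\]
Restriction to a product set does not increase the rank or these norms. A kernel
which is a sum of $d$ products $u(x)v(y)$ of measurable functions has rank at
most~$d$.

\subsection{Annuli}
An \emph{annulus} is a subset of the line of the form
\[
a=a(c,r,R)=\{x\in\RRR:\ r\le|x-c|\le R\},\qquad c\in\RRR,\quad 0\le r<R<\infty .
\]
Its \emph{hull} is $[c-R,c+R]$ and its \emph{hole} is $(c-r,c+r)$. For $r=0$ it is
an interval. Its boundary $\partial a$ has at most four points. For $L\ge1$ we put
$La=a(c,r/L,LR)$. A family of annuli is \emph{$L$-separated} if the sets $La$ are
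pairwise disjoint, and \emph{separated} if it is $10$-separated.

\begin{lem}\label{le:laminar}
If $a,b$ are separated, then either the hulls of $10a$ and $10b$ are disjoint, or
the hull of one of these two sets lies in the hole of the other.
\end{lem}

\begin{proof}
If the hulls meet, an endpoint of one of them, say that of $10b$, lies in the
other. It then lies in the hole of $10a$, together with the component of $10b$
containing it. If $10b$ had a second component outside this hole, a component of
$10a$ would lie in the hole of $10b$. This is impossible, because in both $10a$
and $10b$ the components are longer than the hole.
\end{proof}

\begin{lem}\label{le:inside}
If $a\cap b\ne\emptyset$ and $10b\cap\partial(2a)=\emptyset$, then $10b\subset2a$.
\end{lem}

\begin{proof}
We may take $a=a(0,r,R)$ and $b=a(c,r',R')$. Let $y\in a\cap b$ and let $H$ be the
hole of $10b$. If $H$ misses $\partial(2a)$, so does the hull of $10b$, which is
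then contained in $2a$. Otherwise let $p$ be any point of $H\cap\partial(2a)$.
Since $|p|\le2|y-p|\le2.2R'$, the point $-p$ belongs to the hull of $10b$, hence
to $H$. Thus $[-|p|,|p|]\subset H$, and $y\notin H$ forces $|p|=r/2$. So $H$
contains the hole of $2a$, while the hull of $10b$ contains $y$ but neither of the
points $\pm2R$. The inclusion follows.
\end{proof}

\begin{lem}\label{le:chain}
Every separated family of at least $t8^t$ annuli contains annuli $b_1,\dots,b_t$
such that, for some $z\in\RRR$,
\[
\max_{x\in b_i}|x-z|\le\tfrac12\min_{x\in b_{i+1}}|x-z|,\qquad 1\le i<t .
\]
\end{lem}

\begin{proof}
Order the family by inclusion of the hulls of the sets $10b$. It contains a chain
of length $t$ or an antichain of size $8^t$. If $b_i=a(c_i,r_i,R_i)$ is an
increasing chain, take $z=c_1$. By Lemma~\ref{le:laminar}, $100R_i\le r_{i+1}$ and
$0.9r_i\le|x-z|\le1.1R_i$ on $b_i$, which is enough.

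In an antichain the hulls of the sets $10b$ are disjoint. Among $8^t$ distinct
centres one can find distinct $c_1,\dots,c_t$ with $|c_{i+1}-c_1|\ge4|c_i-c_1|$.
Indeed, some eighth of their convex hull contains $8^{t-1}$ of them; choose
$c_1,\dots,c_{t-1}$ there by induction, and let $c_t$ be the centre farthest from
$c_1$. Take $z=c_1$. The claim follows from $10R_1<|c_2-z|$ and $10R_i<|c_i-z|$
for $i\ge2$.
\end{proof}

\subsection{Packing and covering}
Let $\phi$ be a nonnegative function on the set of annuli, and let $L\ge1$. Denote
by $\NN(t)$ the supremum of the cardinalities of $L$-separated families on which
$\phi>t$, and put
\[
\phi_n=\sup\big\{\min_{i\le n}\phi(b_i):\ b_1,\dots,b_n\text{ are $L$-separated}\big\}.
\]
The sequence $(\phi_n)$ is nonincreasing, and $\NN(t)\ge n$ if and only if
$\phi_n>t$. We define the \emph{packing sum}
\begin{equation}\label{eq:packing}
[\phi]_L=\int_0^\infty\NN(t)\,dt=\sum_{n\ge1}\phi_n,\qquad [\phi]=[\phi]_{10}.
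\end{equation}

We use a theorem of Tardos and Kaiser in the form proved by Alon~\cite{Al}: if a
finite family of sets, each a union of $d$ closed intervals, has no $n+1$ pairwise
disjoint members, then some set of at most $2d^2n$ points meets all its members.
For compact sets this extends to infinite families, by compactness of
$[-\infty,\infty]^{2d^2n}$. Taking $d=2$ gives the following statement.

\begin{lem}\label{le:pierce}
If a family of annuli has no $L$-separated subfamily with $n$ elements, then there
is a set of at most $8n$ points that meets $La$ for every $a$ in the family.
\end{lem}

\begin{lem}\label{le:cover}
Let $n,L\ge1$, let $Z\subset\RRR$ have at most $n$ points, and let
$S\subset\RRR\setminus Z$ be compact. Then $S$ can be covered by at most $C_Ln$
annuli $a$, each of which meets $S$ and satisfies $La\cap Z=\emptyset$.
\end{lem}

\begin{proof}
We may assume $Z\ne\emptyset$. Call the components of $\RRR\setminus Z$
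\emph{gaps}. To $y\in S$ assign a pair $(z,l)$, where $z$ is a nearest point of
$Z$ and $2^l\le|y-z|<2^{l+1}$. The integers $l$ stay in a bounded interval. We
consider all pairs $(z,l)$ with $l$ in this interval for which $z$ is an endpoint
of a gap of length at least $2^l$; these include the assigned pairs. Call such a
pair \emph{crowded} if $2^l/L\le|z'-z|\le2^{l+1}L$ for some $z'\in Z$.

For a crowded pair, the gaps between $z$ and $z'$ have total length at least
$2^l/L$, are not longer than $2^{l+1}L$, and lie within that distance from $z$.
For fixed $l$, an interval shorter than $2^l$ contains at most two of the points
$z$ under consideration, so each gap is used at most $C_L$ times. The number of
crowded pairs is therefore at most
\[
C_L\sum_{g\text{ bounded gap}}\ \sum_{l:\ 2^{l+1}L\ge|g|}2^{-l}|g|\le C_Ln .
\]

The points of $S$ assigned to a crowded pair are at distance at least $2^l$ from
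$Z$. Cover them by $C_L$ intervals of radius $2^l/(2L)$ centred at such points.
For each $z$, the values of $l$ for which the pair is not crowded form maximal runs
$l'\le l\le l''$, and there are at most $C_Ln$ runs altogether. To each run
attach $a(z,2^{l'},2^{l''+1})$; its $L$-fold enlargement misses $Z$. Finally,
discard the annuli that miss $S$.
\end{proof}

\section{Truncated Toeplitz operators and Loewner kernels}

A kernel $T$ on $\Omega\times\Omega$ is a \emph{Loewner kernel on $\Omega$} if, for
some Borel function $f$,
\[
(x-y)T(x,y)=f(x)-f(y)\qquad\sigma\otimes\sigma\text{-a.e.}
\]
Such a kernel is symmetric. Its values $T(x,x)$ at atoms of $\sigma$ are
unrestricted. If $\Omega$ is compact, the constants and the kernels
\[
E_{\gamma,\zeta}(x,y)=\frac{\gamma}{(x-\zeta)(y-\zeta)},\qquad
\gamma\in\CCC,\quad\zeta\in\RRR\setminus\Omega,
\]
are Loewner kernels of rank at most one, corresponding to $f(x)=\alpha x$ and
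$f(x)=-\gamma/(x-\zeta)$. We call them \emph{elementary}.

Let $\Theta$ be a nonconstant inner function in the unit disc, and let $P_\Theta$
be the orthogonal projection onto $K_\Theta$. For $\varphi\in L^2$ the truncated
Toeplitz operator $A_\varphi$ is defined on $K_\Theta\cap H^\infty$ by
$A_\varphi h=P_\Theta(\varphi h)$. The conjugation $\omega h=\Theta\overline{zh}$
of $K_\Theta$ exchanges
\[
k_\lambda(z)=\frac{1-\overline{\Theta(\lambda)}\Theta(z)}{1-\bar\lambda z}
\qquad\text{and}\qquad
\tilde k_\lambda(z)=\frac{\Theta(z)-\Theta(\lambda)}{z-\lambda}.
\]
By~\cite[Sections 2--4]{Sa}, every bounded truncated Toeplitz operator $A$ has a
symbol $\varphi_++\overline{\varphi_-}$ with $\varphi_\pm\in K_\Theta$, and
\begin{equation}\label{eq:sarason}
\omega A\omega=A^*,\qquad A-A_zAA_z^*=\varphi_+\otimes k_0+k_0\otimes\varphi_- .
\end{equation}

The \emph{Clark measure} $\nu$ is the measure on the unit circle whose Poisson
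integral is $\operatorname{Re}\frac{1+\Theta}{1-\Theta}$. One has $\Theta=1$
$\nu$-a.e., and the passage to nontangential boundary values is a unitary operator
$V:K_\Theta\to L^2(\nu)$~\cite{Cl,Po}. After a rotation we may assume
$\nu(\{1\})=0$. Put $\xi(x)=\frac{x-i}{x+i}$ and
$d\sigma(x)=(1+x^2)\,d\nu(\xi(x))$. Then
\[
(\mathcal Vh)(x)=\frac{(Vh)(\xi(x))}{x+i}
\]
defines a unitary operator from $K_\Theta$ onto $L^2(\sigma)$. The next fact is
essentially known; see~\cite{CRW} for finite Blaschke products.

\begin{prop}\label{pr:clark}
If $A$ is a Hilbert--Schmidt truncated Toeplitz operator on $K_\Theta$, then the
kernel $T_A$ of $\mathcal VA\mathcal V^*$ is a Loewner kernel on $\RRR$.
\end{prop}

\begin{proof}
For $h\in K_\Theta$ we have $zh=A_zh+\langle h,\tilde k_0\rangle\Theta$. Thus
$VA_zV^*$ differs from multiplication by the variable by an operator whose range
consists of constants. The function $Vk_0$ is also constant. By~\eqref{eq:sarason},
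the kernel $G$ of $VAV^*$ satisfies
$(1-\xi\bar\eta)G(\xi,\eta)=g_1(\xi)-g_2(\eta)$ for some functions $g_1,g_2$. Since
\[
T_A(x,y)=\frac{G(\xi(x),\xi(y))}{(x+i)(y-i)},\qquad
1-\xi(x)\overline{\xi(y)}=\frac{-2i(x-y)}{(x+i)(y-i)},
\]
we get $(x-y)T_A(x,y)=f_1(x)-f_2(y)$. Next,
$\mathcal V\tilde k_\lambda=\overline{\mathcal Vk_\lambda}$, so $\mathcal V$
carries $\omega$ to complex conjugation. Hence $T_A$ is symmetric,
by~\eqref{eq:sarason}, and we may take $f=(f_1+f_2)/2$.
\end{proof}

Away from the diagonal, Loewner kernels are very close to kernels of small rank.

\begin{lem}\label{le:far}
Let $T$ be a Loewner kernel on $\Omega$, let $a$ be an annulus, and let
$\Omega_1\subset\Omega\setminus2a$, $\Omega_2\subset\Omega\cap a$. Let $G=T-P$ on
$\Omega_1\times\Omega_2$, where $\rank P\le2$. For each integer $l\ge0$, $G$ is the
sum of a kernel of rank at most $12l$ and a kernel of trace norm at most
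$C2^{-l}\|G\|_2$. In particular, $\|G\|_1\le C\|G\|_2$.
\end{lem}

\begin{proof}
We may take $a=a(0,r,R)$. Put $\rho(x,y)=y/x$ if $|x|>2R$, and $\rho(x,y)=x/y$ if
$|x|<r/2$. Then $|\rho|\le1/2$ on $\Omega_1\times\Omega_2$, and $(1-\rho)T$ equals
$(f(x)-f(y))/x$ in the first case and $(f(y)-f(x))/y$ in the second. So each term
of the series $G=\sum_{i\ge0}\rho^i(1-\rho)G$ has rank at most $2(2+4)=12$, and
the $i$th term has Hilbert--Schmidt norm at most $2^{1-i}\|G\|_2$.
\end{proof}

\section{The trace class and operator Lipschitz functions}

\begin{question1}
For an arbitrary inner function $\Theta$, which truncated Toeplitz operators on
$K_\Theta$ are of trace class?
\end{question1}

By Proposition~\ref{pr:clark}, it is enough to answer this for Loewner kernels. For
a Loewner kernel $T$ on $\RRR$ and an annulus $b$, define
\begin{equation}\label{eq:beta}
\beta(b)=\inf_{\alpha,\gamma,\zeta}\Big(\iint_{b\times b}
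\Big|T(x,y)-\alpha-\frac{\gamma}{(x-\zeta)(y-\zeta)}\Big|^2d\sigma(x)\,d\sigma(y)\Big)^{1/2}.
\end{equation}
Here $\alpha,\gamma\in\CCC$, and $\zeta$ lies in the hole of $b$. If $b$ is an
interval, the last term is omitted.

\begin{thm}\label{th:main}
Let $\sigma$ be any positive measure on $\RRR$ that is finite on bounded sets, and
let $T\in L^2(\sigma\otimes\sigma)$ be a Loewner kernel. Let $\NN(t)$ be the largest
number of separated annuli $b$ with $\beta(b)>t$. Then
\[
\|T\|_1\asymp\|T\|_2+\int_0^\infty\NN(t)\,dt .
\]
In particular, for every inner function $\Theta$, a truncated Toeplitz operator $A$
on $K_\Theta$ is of trace class if and only if it is Hilbert--Schmidt and the
function $\NN$ associated with $T_A$ is integrable.
\end{thm}

Compression to diagonal blocks gives $\NN(t)\le\|T\|_1/t$ for any kernel at all.
This bound just fails to be integrable, and the necessity part of the theorem
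consists in removing the resulting logarithm.

\begin{question2}
Which functions on $\RRR$ are operator Lipschitz?
\end{question2}

Denote by $\|f\|_{\OL}$ the best constant in the definition. Operator Lipschitz
functions are differentiable everywhere~\cite{JW}, so we consider only
differentiable $f$. Put $\Delta f(x,y)=\frac{f(x)-f(y)}{x-y}$ for $x\ne y$ and
$\Delta f(x,x)=f'(x)$. Let $\NN_{f,\sigma}$ be the counting function of
Theorem~\ref{th:main} for $T=\Delta f$.

\begin{thm}\label{th:OL}
For every differentiable $f:\RRR\to\CCC$,
\[
\|f\|_{\OL}\asymp\sup_{\RRR}|f'|+\sup_\sigma\int_0^\infty\NN_{f,\sigma}(t)\,dt,
\]
where $\sigma$ runs over the finitely supported probability measures on $\RRR$.
Thus $f$ is operator Lipschitz if and only if the right-hand side is finite.
\end{thm}

The classical example of the absolute value (compare~\cite{Da}) explains why
annuli are needed.

\begin{example}
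Let $f(x)=|x|$, let $\sigma$ be uniformly distributed on the points $\pm4^{-i}$,
$1\le i\le n$, and let $T=\Delta f$. In a separated family of intervals at most one
contains the origin, and $\beta$ vanishes on the others. If only intervals were
counted, the right-hand side in Theorem~\ref{th:main} would be at most $2$.
However, $T(4^{-i},-4^{-j})=\sgn(j-i)+O(4^{-|i-j|})$, and the sign matrix has
trace norm of order $n\log n$. So $\|T\|_1$ grows at least like $\log n$.
\end{example}

We prove the two halves of Theorem~\ref{th:main} in stronger forms, which are
needed in Section~7. Let
\[
\tau(b)=\min\{\|T-P\|_b:\ \rank P\le2\},
\]
and, with the same range of parameters as in~\eqref{eq:beta}, let
\[
\beta^*(b)=\inf_{\alpha,\gamma,\zeta}\Big(\|T-\alpha-E_{\gamma,\zeta}\|_b
+\sup_{t>0}|\gamma|\,t^{-2}\sigma\big(b\cap[\zeta-t,\zeta+t]\big)\Big).
\]
Clearly $\tau\le\beta\le\beta^*\le\|T\|_2$. In view of~\eqref{eq:packing},
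Theorem~\ref{th:main} follows from Propositions~\ref{pr:upper} and~\ref{pr:lower}.

\section{Sufficiency}

\begin{prop}\label{pr:upper}
For every $L\ge1$ and every Loewner kernel $T$ on $\RRR$,
\[
\|T\|_1\le C_L\big(\|T\|_2+[\tau]_L\big).
\]
\end{prop}

\begin{proof}
Assume that $[\tau]_L=\sum\tau_n$ is finite. Fix $j\ge0$ and put $n=2^j$. By
Lemma~\ref{le:pierce}, some set $Z$ of at most $8n$ points meets $Lb$ whenever
$\tau(b)>\tau_n$. Choose a compact set $S\subset\RRR\setminus Z$ so large that the
$L^2$ norm of $T$ on $\RRR\times(\RRR\setminus(S\cup Z))$ is at most
$2^{-j}\|T\|_2$. By Lemma~\ref{le:cover}, $S$ is covered by at most $C_Ln$ annuli
$a$ with $2La\cap Z=\emptyset$. For each of them there is a kernel $P_a$ of rank
at most two with $\|T-P_a\|_{2a}\le\tau_n$.

The points of $Z$ and the endpoints of these annuli divide $\RRR$ into at most
$C_Ln$ pieces $J$, which are single points or open intervals. Define $F_j$ on each
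strip $\RRR\times J$ as follows. If $J$ is a point, $F_j=0$. If $J$ is an interval
contained in one of the annuli, choose such an $a$ and put
$F_j=\one_{2a}(x)(T-P_a)$. The remaining intervals miss $S\cup Z$, and there we put
$F_j=T$. Then
\begin{equation}\label{eq:Fj}
\|F_j\|_2\le C_L2^{j/2}\tau_{2^j}+2^{-j}\|T\|_2 .
\end{equation}
Put also $F_{-1}=T$, with the trivial partition.

Let $J$ be a piece of the common refinement of the partitions for $j-1$ and $j$. If
$J$ is a point, any kernel on $\RRR\times J$ has rank at most one. Otherwise, on
$\RRR\times J$ we have $F_{j-1}=\one_D(x)(T-P)$ and $F_j=\one_{D'}(x)(T-P')$. Here
$P,P'$ have rank at most two, and each of $D,D'$ is either $\RRR$ or a set $2a$
with $J\subset a$. Thus
\[
F_{j-1}-F_j=\one_{D\cap D'}(x)(P'-P)+\one_{D\setminus D'}(x)(T-P)
-\one_{D'\setminus D}(x)(T-P').
\]
The three terms have disjoint supports. The first has rank at most four, and
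Lemma~\ref{le:far} applies to the other two. On every strip, therefore, the trace
norm of $F_{j-1}-F_j$ is at most $C$ times its Hilbert--Schmidt norm. There are at
most $C_L2^j$ strips, so
\[
\|F_{j-1}-F_j\|_1\le C_L2^{j/2}\big(\|F_{j-1}\|_2+\|F_j\|_2\big).
\]
By~\eqref{eq:Fj}, $\|F_j\|_2\to0$, so that $T=\sum_{j\ge0}(F_{j-1}-F_j)$. It
remains to add the estimates, using $\sum_j2^j\tau_{2^j}\le2[\tau]_L$.
\end{proof}

\section{Necessity}

There are three steps. We first approximate a Loewner kernel of nearly low rank by
an elementary kernel on one of many separated annuli. Iterating, we approximate any
Loewner kernel of trace class locally by sums of elementary kernels. Finally we
show that on most annuli such a sum can be replaced by two terms.

\subsection{Kernels of nearly low rank}

\begin{lem}\label{le:local}
Let $k$ be a sufficiently large integer and $N=2^{k^4}$. Let $T=X+Y+H$ be a Loewner
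kernel on $\Omega$, where $X,Y,H$ are arbitrary kernels with $\rank X\le40k$ and
$\|Y\|_1<\infty$. Then among any $N$ separated annuli contained in $\Omega$ there
is one, $b$, and there is an elementary kernel $E$ on $b$, such that
\[
\|T-E\|_b\le C\Big(\frac{2^{-k}\|X\|_2+\|Y\|_1}{N}+\|H\|_2\Big).
\]
The constant $C$ does not depend on $k$.
\end{lem}

\begin{proof}
Put
\[
m=40k,\qquad\delta=4^{-k},\qquad w=\frac{8\|X\|_1}N,\qquad
\eta=\delta w+\frac{8\|Y\|_1}N+\|H\|_2 .
\]
Since $\delta\|X\|_1\le\delta\sqrt m\|X\|_2\le2^{-k}\|X\|_2$, it suffices to obtain
$\|T-E\|_b\le60\eta$.

Let $b_1,\dots,b_N$ be the annuli, and denote restriction to $b_i\times b_j$ by the
subscript $ij$. Write $X=UV^*$, where $U,V:\CCC^m\to L^2(\Omega,\sigma)$ and
$\|U\|_2^2=\|V\|_2^2=\|X\|_1$. Factor $Y$ in the same way through $\ell^2$. Put
$U_i=\one_{b_i}U$ and $V_i=\one_{b_i}V$. Chebyshev's inequality, applied to the
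four factors, gives a set of at least $N/2$ indices on which
\[
\|U_i\|_2^2\le w,\qquad\|V_i\|_2^2\le w,\qquad\|Y_{ij}\|_2\le8\|Y\|_1/N .
\]
The corresponding matrices $G_i=(V_i^*V_i)^{1/2}$ lie in a ball of radius $\sqrt w$
in a Euclidean space of dimension $m^2$. This ball is covered by
$(5/\delta)^{m^2}=2^{O(k^3)}$ sets of diameter at most $\delta\sqrt w$. We can thus
keep at least $\sqrt N$ indices for which $\|G_i-G_j\|_2\le\delta\sqrt w$. For any
orthogonal projection $Q$ in $L^2(b_i,\sigma)$ we have
$\|QX_{ij}\|_2=\|QU_iG_j\|_2$. Hence, for the indices kept,
\begin{equation}\label{eq:same}
\big|\,\|QT_{ij}\|_2-\|QT_{ii}\|_2\,\big|\le2\eta,\qquad
\delta\|T_{ij}\|_2\le\eta .
\end{equation}

Apply Lemma~\ref{le:chain} to these annuli with $t=4k+2$. Take the terms numbered
$1$, $2k+1$, $2k+2$, $4k+2$ and rename them $b_1,b_2,b_3,b_4$. Translating, we may
assume $z=0$. For $x_i\in b_i$ we then have
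\[
|x_1|\le\delta|x_2|,\qquad|x_2|\le\tfrac12|x_3|,\qquad|x_3|\le\delta|x_4| .
\]
For $j=2,3$ let $u_j$ and $v_j$ be the norms of the functions $1$ and $1/y$ in
$L^2(b_j,\sigma)$. The middle inequality gives
\begin{equation}\label{eq:cross}
v_3u_2\le\tfrac12v_2u_3 .
\end{equation}

Let $Q_1$ be the projection onto the orthogonal complement of $1$ in
$L^2(b_1,\sigma)$, and let $Q_4$ be the projection onto the orthogonal complement
of $1/x$ in $L^2(b_4,\sigma)$. Put $\eta_i=\|Q_iT_{ii}\|_2$ for $i=1,4$. The
function $f$ associated with $T$ is square integrable on each $b_i$, because
$f(x)-f(y)$ is square integrable on $b_i\times b_i$. Let $j=2,3$. On
$b_1\times b_j$ the kernel $T$ differs from $(1-x/y)T=(f(y)-f(x))/y$ by at most
$\delta|T|$. On $b_4\times b_j$ it differs from $(1-y/x)T=(f(x)-f(y))/x$ by at most
$\delta|T|$. In both cases the projection, acting in the variable $x$, annihilates
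the term containing $f(y)$. With $p_1=\|Q_1f\|$ and $p_4=\|Q_4(f/x)\|$, we obtain
from~\eqref{eq:same}
\[
|p_1v_j-\eta_1|\le3\eta,\qquad|p_4u_j-\eta_4|\le3\eta,\qquad j=2,3 .
\]
If both $\eta_1$ and $\eta_4$ exceeded $30\eta$, multiplying~\eqref{eq:cross} by
$p_1p_4$ would give $0.9^2\le\frac12\cdot1.1^2$, which is false. So
$\eta_i\le30\eta$ for $i=1$ or $i=4$.

Since $T$ is symmetric and $Q_i$ commutes with complex conjugation,
$\|T_{ii}Q_i\|_2=\eta_i$ as well. The kernel $E=(I-Q_i)T_{ii}(I-Q_i)$ is a multiple
of $1$ or of $1/(xy)$, and $\|T-E\|_{b_i}\le60\eta$.
\end{proof}

\subsection{A tree of approximants}
Below, annuli belonging to different generations are regarded as distinct objects,
even if they coincide as sets.

\begin{prop}\label{pr:tree}
There is an absolute integer $q\ge2$ with the following property. Put $n_j=2q^j$.
For every Loewner kernel $T$ on $\RRR$ of trace class there are numbers
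$\lambda_j\ge0$, $j\ge0$, with
\begin{equation}\label{eq:lambda}
\lambda_j\le q^2\lambda_{j+1},\qquad\sum_{j\ge0}n_j\lambda_j\le C\|T\|_1,
\end{equation}
such that for every finite $S\subset\RRR$ one can find sets $Z_j$ and families of
annuli $\AAA_j$, each with at most $n_j$ elements, satisfying:

{\rm(a)} $\AAA_j$ covers $S\setminus Z_j$, and $\partial(2a)\subset Z_j$ for
$a\in\AAA_j$;

{\rm(b)} for $a\in\AAA_j$ there is a Loewner kernel $P_a$ on $4a$ with
$\|T-P_a\|_{4a}\le\lambda_j$;

{\rm(c)} $\AAA_0$ consists of one interval $a$, for which $P_a=0$; for $j\ge1$ each
$a\in\AAA_j$ has a parent $\hat a\in\AAA_{j-1}$ such that $4a\subset2\hat a$ and
$P_a-P_{\hat a}$ is elementary on $4a$.
\end{prop}

\begin{proof}
Let $k$ be a large integer, to be fixed in the last step. Until then no constant
$C$ depends on $k$. Put $N=2^{k^4}$, $q=C_0k^5N$, and
\[
d_j=\Big(\sum_{i>n_j}s_i(T)^2\Big)^{1/2},\qquad\lambda_0=\|T\|_2,\qquad
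\lambda_{j+1}=C_1\Big(\frac{2^{-k}\lambda_j}N+\frac{d_j}{\sqrt{n_j}}\Big).
\]
The absolute positive integers $C_1$ and $C_0$ are determined in Steps~1 and~2.
Note that $\lambda_j\le N^2\lambda_{j+1}$. For $j=0$ take an interval $a\supset S$
and $Z_0=\partial(2a)$. Suppose that generations $0,\dots,j$ have been constructed.

Call an annulus $a$ \emph{admissible} if it meets $S$ and $40a\cap Z_j=\emptyset$.
By (a), it meets some annulus of $\AAA_j$; choose one and call it $\hat a$.
Lemma~\ref{le:inside}, applied to $\hat a$ and $4a$, gives $40a\subset2\hat a$. Put
$P_a=P_{\hat a}$. Say that an annulus $b$ is \emph{rough in $a$} if $40b\subset2a$
and
\[
\|T-P_a-E\|_{4b}>\lambda_{j+1}\quad\text{for every elementary kernel $E$ on $4b$.}
\]
An admissible annulus is \emph{bad} if there is a $40$-separated family of $N$
annuli that are rough in it.

\smallskip
\emph{Step 1: there is no $40$-separated family of $M=k^5n_j$ bad annuli.}
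Suppose that $\mathcal G$ is such a family. Within this step, treat it as
generation $j+1$, with the parents just chosen. Let
$\Omega=\bigcup_{g\in\mathcal G}2g$. For $a$ in generation $i\le j+1$, let
$\Omega_a$ be the union of the sets $2g$ over those $g\in\mathcal G$ that descend
from $a$, or equal $a$ when $i=j+1$. Then $\Omega_a\subset2a$. On
$\Omega\times\Omega$ define
\[
F_i=\sum_{a\text{ in generation }i}\one_{4a}(x)\one_{\Omega_a}(y)(T-P_a).
\]
Thus $F_0$ is the restriction of $T$, and $F_{j+1}$ is the orthogonal sum of the
kernels $T_g=T-P_g$ on $2g\times2g$, $g\in\mathcal G$. For $1\le i\le j+1$,
\begin{equation}\label{eq:telescope}
F_{i-1}-F_i=\sum_{a\text{ in generation }i}
\big(\one_{4\hat a\setminus4a}(x)(T-P_{\hat a})+\one_{4a}(x)(P_a-P_{\hat a})\big)
\one_{\Omega_a}(y).
\end{equation}
By Lemma~\ref{le:far}, applied with the annulus $2a$, each summand is the sum of a
kernel of rank at most $12l+1$ and a kernel of trace norm at most
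$C2^{-l}\lambda_{i-1}$, for any $l$.

For $i\le j$ take $l=3k^4(j-i+1)$. If $k$ is large, the ranks add up to at most
\[
\sum_{i\le j}37k^4(j-i+1)n_i\le148k^4n_j\le M .
\]
Since $\lambda_{i-1}\le N^{2(j-i+1)}\lambda_j$, the trace norms add up to at most
\[
C\sum_{i\le j}n_iN^{-(j-i+1)}\lambda_j\le C2^{-k}M\lambda_j .
\]
For $i=j+1$ there are $M$ summands, and we take $l=k$. Finally, $F_0$ is within
Hilbert--Schmidt distance $d_j$ of a kernel of rank at most $n_j$. Summing
\eqref{eq:telescope} over $i$, we obtain
\[
\bigoplus_{g\in\mathcal G}T_g=X+Y+H,\qquad\rank X\le13kM,\quad
\|Y\|_1\le C2^{-k}M\lambda_j,\quad\|H\|_2\le d_j .
\]

The singular numbers of this operator with indices $13kM+2i-1$ and $13kM+2i$ are at
most $s_i(Y)+s_i(H)$. So its sequence of singular numbers is a sum of three
nonnegative sequences: one with at most $13kM$ nonzero terms, one of $\ell^1$ norm
at most $2\|Y\|_1$, and one of $\ell^2$ norm at most $\sqrt2\,d_j$. These singular
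numbers are those of the blocks $T_g$ taken together. Splitting the Schmidt
expansion of each block accordingly gives $T_g=X_g+Y_g+H_g$, with
$\|X_g\|_2\le\|T_g\|_2\le\lambda_j$. By averaging over the $M$ blocks, we find $g$
such that
\[
\rank X_g\le39k,\qquad\|Y_g\|_1\le C2^{-k}\lambda_j,\qquad
\|H_g\|_2^2\le6d_j^2/M .
\]
Since $g$ is bad, there are $N$ annuli $b$, rough in $g$, for which the annuli $4b$
are separated. Apply Lemma~\ref{le:local} to $T_g$ and these annuli $4b$. For one
of them and for an elementary $E$,
\[
\|T-P_g-E\|_{4b}\le C\Big(\frac{2^{-k}\lambda_j}N+\frac{d_j}{\sqrt{n_j}}\Big).
\]
If $C_1$ is at least this absolute constant, we have a contradiction with
roughness.

\smallskip
\emph{Step 2: the next generation.}
By Step~1 and Lemma~\ref{le:pierce}, there is a set $Z'\supset Z_j$ of at most $9M$
points that meets $40a$ for every bad $a$. Cover $S\setminus Z'$ as in
Lemma~\ref{le:cover}, with $L=40$, by a family $\AAA'$ of at most $CM$ annuli. They
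are admissible and not bad. So for each $a\in\AAA'$ some set of at most $8N$ points
meets $40b$ for every $b$ rough in $a$. Add all these points and the sets
$\partial(2a)$, $a\in\AAA'$, to $Z'$. The resulting set $Z''$ has at most $CMN$
points.

Let $\AAA_{j+1}$ be a cover of $S\setminus Z''$ given by Lemma~\ref{le:cover}, again
with $L=40$. Let $Z_{j+1}$ be the union of $Z''$ and the sets $\partial(2b)$,
$b\in\AAA_{j+1}$. For a suitable absolute $C_0$, both $\AAA_{j+1}$ and $Z_{j+1}$
have at most $C_0MN=n_{j+1}$ elements, and (a) holds. Each $b\in\AAA_{j+1}$
contains a point of $S\setminus Z'$, so it meets some $a\in\AAA'$. By
Lemma~\ref{le:inside}, $40b\subset2a$. Since $40b$ misses $Z''$, the annulus $b$ is
not rough in $a$. Choose an elementary $E$ with
$\|T-P_a-E\|_{4b}\le\lambda_{j+1}$, and put $P_b=P_a+E$, $\hat b=\hat a$. Then (b)
and (c) hold.

\smallskip
\emph{Step 3: summation.}
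Fix $k$ so large that the preceding steps are valid and $C_0C_1k^52^{-k}\le1/2$.
Then
\[
n_{j+1}\lambda_{j+1}\le\tfrac12n_j\lambda_j+C_1q\sqrt{n_j}\,d_j .
\]
As $d_j\le\sum_{i\ge j}\sqrt{n_{i+1}}\,s_{n_i}(T)$, we have
$\sum_j\sqrt{n_j}\,d_j\le C\sum_in_is_{n_i}(T)\le C\|T\|_1$. This
proves~\eqref{eq:lambda}.
\end{proof}

\subsection{Merging the poles}

\begin{prop}\label{pr:lower}
For every Loewner kernel $T$ on $\RRR$ we have $[\beta^*]\le C\|T\|_1$.
\end{prop}

\begin{proof}
We may assume that $T$ is of trace class. Let $C_2$ be a large absolute integer.
For $1\le j\le J$, let $\BBB_j$ be any separated family of $C_2n_j$ annuli. The
sequence $(\beta^*_n)$ is nonincreasing and bounded by $\|T\|_2$, so it is enough
to prove
\begin{equation}\label{eq:goal}
\sum_{j=1}^Jn_j\min_{b\in\BBB_j}\beta^*(b)\le C\|T\|_1 .
\end{equation}
Apply Proposition~\ref{pr:tree} with a finite set $S$ that meets all these annuli.
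Call $a\in\AAA_i$, $i\ge1$, \emph{polar} if the elementary kernel $P_a-P_{\hat a}$
was chosen in the form $E_{\gamma_a,\zeta_a}$. For such $a$ put
\[
d\mu_a(x)=|\gamma_a|\,|x-\zeta_a|^{-2}\one_{4a}(x)\,d\sigma(x).
\]
Then $\|E_{\gamma_a,\zeta_a}\|_b=\mu_a(b)$ for $b\subset4a$, and
$\mu_a(\RRR)\le\lambda_i+\lambda_{i-1}$. For a dyadic interval $I$, with concentric
triple $3I$, define
\[
W(I)=\sum_{a\text{ polar}}\int_{3I}
\min\Big(\frac{|I|}{|x-\zeta_a|},\frac{|x-\zeta_a|}{|I|}\Big)\,d\mu_a(x).
\]
Summing first over $I$ and using~\eqref{eq:lambda}, we get
\begin{equation}\label{eq:W}
\sum_IW(I)\le C\sum_{a\text{ polar}}\mu_a(\RRR)\le C\|T\|_1 .
\end{equation}
Let $W_1\ge W_2\ge\cdots$ be the decreasing rearrangement of the numbers $W(I)$.
Let $\Lambda_i$ be the set of poles $\zeta_a$ from generations $1,\dots,i$; it has
at most $2n_i$ points.

Fix $j$. For $b=a(c,r,R)\in\BBB_j$, let $\Lambda_i(b)$ be the part of $\Lambda_i$
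lying in the hole of $10b$. Put $\delta_i=q^{-3(j-i+1)}$. We claim that some
$b\in\BBB_j$ has the following properties:
\begin{enumerate}
\item[(i)] $10b$ contains no point of $Z_j\cup\Lambda_j$, and no right endpoint of a
dyadic interval $I$ with $W(I)>W_{n_j}$;
\item[(ii)] $\diam\Lambda_i(b)\le\delta_ir$ whenever $1\le i\le j$ and
$\Lambda_i(b)\ne\emptyset$.
\end{enumerate}
Indeed, (i) fails for at most $4n_j$ annuli. For fixed $i$, any two of the sets
$\Lambda_i(b)$ are nested or disjoint, by Lemma~\ref{le:laminar}. So at most $4n_i$
different nonempty sets occur. The annuli that give the same nonempty set
$\Lambda$ form a chain in which $r$ grows at least by a factor $100$ at each step,
and $r\ge\diam\Lambda$. At most $1+\log_2(1/\delta_i)$ of them violate (ii) for
this $i$. Hence (ii) fails for at most $C\sum_{i\le j}(j-i+1)n_i\le Cn_j$ annuli.
The claim follows if $C_2$ is large enough.

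Take such a $b$. By (i), property (a) and Lemma~\ref{le:inside}, we have
$10b\subset2a_j$ for some $a_j\in\AAA_j$. Let $a_i\in\AAA_i$ be its ancestors. On
$b\times b$, the kernel $T$ is within $\lambda_j$ of $P_{a_j}$, which is a constant
plus the sum of the kernels $E_{\gamma_a,\zeta_a}$ over the polar $a$ among
$a_1,\dots,a_j$. By (i), each of these poles lies either outside the hull of $10b$
or in its hole.

For $t>0$ with $r\le t\le R$, let $I_t$ be the dyadic interval containing $c+t$ for
which $4t\le|I_t|<8t$. Its right endpoint belongs to $10b$, so $W(I_t)\le W_{n_j}$.
Moreover, $3I_t\supset[c-2t,c+2t]$.

If $|\zeta_a-c|>10R$, replace $E_{\gamma_a,\zeta_a}$ by the constant
$\gamma_a(c-\zeta_a)^{-2}$. On $b\times b$ the relative error is at most
$3R/|c-\zeta_a|$. The total error of these replacements, in the norm
$\|\cdot\|_b$, is at most
\[
\sum_a\frac{3R}{|c-\zeta_a|}\,\mu_a(b)\le W(I_R)\le W_{n_j}.
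\]
If some of the poles lie in the hole of $10b$, choose $\zeta$ in the first nonempty
set $\Lambda_i(b)$, and replace each corresponding $E_{\gamma_a,\zeta_a}$ by
$E_{\gamma_a,\zeta}$. If $a=a_i$, then $\zeta$ and $\zeta_a$ both belong to
$\Lambda_i(b)$, and the relative error is at most
$3|\zeta-\zeta_a|/r\le3\delta_i$. By~\eqref{eq:lambda}, the total error is at most
$\sum_{i\le j}3\delta_i(\lambda_i+\lambda_{i-1})\le C\lambda_j$. We arrive at
\[
\|T-\alpha-E_{\gamma,\zeta}\|_b\le C\lambda_j+W_{n_j},
\]
where $\gamma$ is the sum of the $\gamma_a$ over the poles in the hole. If there
are none, the term $E_{\gamma,\zeta}$ is absent.

It remains to estimate the second term in $\beta^*$. Let $r\le t\le R$ and
$b_t=\{x\in b:t\le|x-c|\le2t\}$. For the poles in the hole,
$|x-\zeta_a|\asymp t\asymp|I_t|$ on $b_t$. Therefore
$|\gamma|\sigma(b_t)\le Ct^2W(I_t)\le Ct^2W_{n_j}$. For $s>0$, the set
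$b\cap[\zeta-s,\zeta+s]$ is covered by the sets $b_t$ with
$t=2^lr\le\min(R,2s)$, $l\ge0$. Summing, we get
$|\gamma|\sigma(b\cap[\zeta-s,\zeta+s])\le Cs^2W_{n_j}$.

Thus $\beta^*(b)\le C(\lambda_j+W_{n_j})$. Since
$\sum_jn_jW_{n_j}\le C\sum_IW(I)$, inequality~\eqref{eq:goal} follows
from~\eqref{eq:lambda} and~\eqref{eq:W}.
\end{proof}

This completes the proof of Theorem~\ref{th:main}.

\section{Operator Lipschitz functions}

We use the following known fact~\cite[Chapter 3]{AP}: for differentiable $f$, the
seminorm $\|f\|_{\OL}$ equals the Schur multiplier norm of $\Delta f$ on
$\RRR\times\RRR$. In other words, it is the supremum of the trace norms of the
finite matrices $(u_iv_j\Delta f(x_i,x_j))$, over distinct points $x_i$ and unit
vectors $u,v$.

\begin{proof}[Proof of Theorem~\ref{th:OL}]
If $\sigma=\sum\sigma_i\delta_{x_i}$ is a probability measure, the kernel $\Delta f$
has the above matrix with $u_i=v_i=\sqrt{\sigma_i}$. Conversely, given $u$ and $v$,
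put $\sigma_i=(|u_i|^2+|v_i|^2)/2$. The matrix for $u,v$ is obtained from the
matrix for $\sigma$ by multiplying on both sides by diagonal matrices of norm at
most $\sqrt2$. Hence
\begin{equation}\label{eq:schur}
\sup_\sigma\|\Delta f\|_1\le\|f\|_{\OL}\le2\sup_\sigma\|\Delta f\|_1 .
\end{equation}
Since $\sup_\sigma\|\Delta f\|_2=\sup|f'|$, the result follows from
Theorem~\ref{th:main}.
\end{proof}

The divided difference of an inverse function is the reciprocal of that of the
function. Trace norms and Schur multiplier norms are hard to follow under such a
pointwise operation, while mean square errors are not.

\begin{thm}\label{th:inverse}
Let $f:\RRR\to\RRR$ be operator Lipschitz, and suppose that
\[
|x-y|\le|f(x)-f(y)|\le\kappa|x-y|,\qquad x,y\in\RRR .
\]
Then $f^{-1}$ is operator Lipschitz, and $\|f^{-1}\|_{\OL}\le C_\kappa\|f\|_{\OL}$.
Consequently, for all bounded selfadjoint $A,B$,
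\[
\|A-B\|\le C_\kappa\|f\|_{\OL}\,\|f(A)-f(B)\| .
\]
\end{thm}

\begin{proof}
We may assume that $f$ is increasing, so that $T=\Delta f$ takes values in
$[1,\kappa]$. Fix a finitely supported probability measure $\sigma$. We first show
that, for every annulus $b$,
\begin{equation}\label{eq:recip}
\min\{\|1/T-P\|_b:\ \rank P\le2\}\le C_\kappa\beta^*(b).
\end{equation}
Let $\theta>\beta^*(b)$. Choose $\alpha$ and $E=E_{\gamma,\zeta}$ so that both terms
in the definition of $\beta^*(b)$ are at most $\theta$. Taking real parts, we may
assume that $\alpha$ and $\gamma$ are real. On $b$ put
$u(x)=|\gamma|^{1/2}/|x-\zeta|$, with $u=E=0$ if $b$ is an interval. Then
$|E(x,y)|=u(x)u(y)$ and, for $s>0$,
\begin{equation}\label{eq:weak}
\sigma\{u\ge s\}\le\theta s^{-2},\qquad\text{whence}\qquad
\int_{\{u\le s\}}u^4\,d\sigma\le2\theta s^2 .
\end{equation}

Suppose that $|\alpha|>2\kappa$, and let $D=\{u^2\le|\alpha|/4\}$. On $D\times D$ we
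have $|T-\alpha-E|\ge1/2$, so $\sigma(D)\le2\theta$. By~\eqref{eq:weak},
$\sigma(b\setminus D)\le2\theta$. Thus $\|1/T\|_b\le\sigma(b)\le4\theta$, and $P=0$
will do.

Suppose now that $|\alpha|\le2\kappa$. Take $\Phi\in C^2(\RRR)$ of compact support,
with $\Phi(t)=1/t$ on $[1,\kappa]$, and put $P=\Phi(\alpha)+\Phi'(\alpha)E$. Then
\[
|1/T-P|\le C_\kappa\big(|T-\alpha-E|+\min(|E|,|E|^2)\big).
\]
Let $s_0^2=6\kappa$. Where $|E|\ge s_0^2$ we have $|E|\le2|T-\alpha-E|$, so the
$L^2$ norm of $E$ on that set is at most $2\theta$. In particular,
$\int_{\{u\ge s_0\}}u^2\,d\sigma\le2\theta$. On the rest of $b\times b$ we
use~\eqref{eq:weak}:
\[
\iint_{\{|E|<s_0^2\}}|E|^4\,d\sigma\,d\sigma
\le(2\theta s_0^2)^2+2\int_{\{u\ge s_0\}}u(x)^4\,\frac{2\theta s_0^4}{u(x)^2}\,d\sigma(x)
\le C_\kappa\theta^2 .
\]
This proves~\eqref{eq:recip}.

Let $g=f^{-1}$, and let $\sigma'$ be the image of $\sigma$ under $f$. The function
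$g$ is differentiable, and $\Delta g(f(x),f(y))=1/T(x,y)$. Denote by $\tau'$ the
function $\tau$ for the kernel $\Delta g$ and the measure $\sigma'$. To an annulus
$b'=a(f(c),r,R)$ associate $b=a(c,r/\kappa,R)$. Then $g(b')\subset b$ and
$f(10b)\subset10\kappa b'$. So $10\kappa$-separated families of annuli $b'$ give
separated families of annuli $b$, and $\tau'(b')\le C_\kappa\beta^*(b)$
by~\eqref{eq:recip}. Propositions~\ref{pr:upper} and~\ref{pr:lower} now give, on
$L^2(\sigma')$,
\[
\|\Delta g\|_1\le C_\kappa\big(1+[\tau']_{10\kappa}\big)
\le C_\kappa\big(1+[\beta^*]\big)\le C_\kappa\big(1+\|T\|_1\big).
\]
Every finitely supported probability measure arises as some $\sigma'$, and
$\|f\|_{\OL}\ge1$. The theorem follows from~\eqref{eq:schur}.
\end{proof}

\begin{rem}
For Lipschitz graphs in the plane, being operator Lipschitz is therefore a property
of the curve itself. Suppose that $f$ is real and operator Lipschitz, and that
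after a rotation its graph becomes the graph of a Lipschitz function $h$. Then
$h=f_2\circ f_1^{-1}$, where $f_1,f_2$ are real linear combinations of $x$ and
$f(x)$, and $f_1$ is bi-Lipschitz. By Theorem~\ref{th:inverse}, $h$ is operator
Lipschitz.
\end{rem}

\end{document}
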